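\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{propn}{Proposition}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm i}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\ot}{\otimes}
\newcommand{\BR}{\mathbb R}
\newcommand{\BS}{\mathbb S}
\newcommand{\BD}{\mathbb D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CM}{\mathcal M}
\newcommand{\CP}{\mathcal P}
\newcommand{\SA}{\mathsf A}
\newcommand{\SB}{\mathsf B}
\newcommand{\SC}{\mathsf C}
\newcommand{\SD}{\mathsf D}
\newcommand{\SF}{\mathsf F}
\newcommand{\SG}{\mathsf G}
\newcommand{\SK}{\mathsf K}
\newcommand{\SR}{\mathsf R}
\newcommand{\SU}{\mathsf U}
\newcommand{\SW}{\mathsf W}
\newcommand{\SX}{\mathsf X}
\newcommand{\sg}{\mathsf g}

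\begin{document}
\title{On the Clebsch--Gordan decomposition for the modular double of
$\mathcal U_q(\fg_\BR)$ and the cutting operation in quantum higher
Teichm\"uller theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We decompose the tensor product of two positive representations of
$\mathcal U_q(\fg_\BR)$ for every simple Lie algebra $\fg$. This proves the
conjecture of Frenkel and Ip, which was known in type $A$. The
Clebsch--Gordan map is the wave operator of a Dehn twist. The same
construction gives, in all Lie types, a mapping class group equivariant
unitary which cuts the Hilbert space of quantum higher Teichm\"uller theory
along a simple closed curve, provided that each side of the curve contains a
puncture or a marked point.
\end{abstract}

\tableofcontents

\section{Introduction}

The modular double of $\mathcal U_q(\mathfrak{sl}(2,\BR))$ has a series of
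representations by positive self-adjoint operators which is closed under
tensor products \cite{PT}. Nidaiev and Teschner \cite{NT} gave a geometric
explanation. They identified the Clebsch--Gordan map with the operation that
cuts a surface along the curve around two holes in quantum Teichm\"uller
theory. Completeness then follows from Kashaev's diagonalization of the length
operator \cite{Ka}.

Positive representations $\CP_\lambda$ exist for every simple Lie algebra
$\fg$ \cite{FI,I1}, and Frenkel and Ip conjectured that they are again closed
under tensor products. Schrader and Shapiro proved this in type $A$
\cite{SS1,SS2}. They transform the Casimir operators into the Hamiltonians of
a $q$-difference Toda chain, and prove a Plancherel theorem for its explicit
eigenfunctions. In the other types the restriction to the Borel subalgebra has
been decomposed \cite{I2}, while the problem itself is recorded as open in
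\cite{IT}. We solve it.

\begin{thm}\label{CG}
Let $\fg$ be any simple Lie algebra, with rank $r$ and $N$ positive roots, and
let $q=e^{\pi\ii b^2}$, $b>0$. For all $\lambda,\mu$ there is a unitary
operator
\begin{equation}
\SC:\ \CP_\lambda\ot\CP_\mu\ \longrightarrow\
\int_{C_+}^\oplus d\nu\ \CP_\nu\ot\CM^\nu_{\lambda\mu}\,,\qquad
\CM^\nu_{\lambda\mu}\simeq L^2(\BR^{N-r}),
\end{equation}
which carries the self-adjoint operators $\Delta(\mathbf e_i)$,
$\Delta(\mathbf f_i)$, $\Delta(\mathbf K_i)$ to $\mathbf e_i\ot1$,
$\mathbf f_i\ot1$, $\mathbf K_i\ot1$. Here $d\nu$ is Lebesgue measure on the
open Weyl chamber $C_+$.
\end{thm}

We deduce this from a cutting theorem for general surfaces, Theorem \ref{cut}.
It proves, in all Lie types, the Hilbert space statement of the modular functor
conjecture of Fock and Goncharov \cite[Section 6.2]{FG2}, \cite{GS}, for curves
with a puncture or marked point on each side. Every pants decomposition can be
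reached by such cuts. The closest earlier results are those of Teschner in
rank one \cite{T} and the algebraic modular functor theorem in type $A$
\cite{SS3}. We do not treat curves that cut off a subsurface without punctures
or marked points, nor the algebraic part of the conjecture.

Our proof uses neither Casimir operators nor eigenfunctions. The $n$-th power
of a Dehn twist is a Gaussian times a product of quantum dilogarithms, and we
show that this product converges as $n\to\infty$. There are two main steps.
Differentiating the pentagon identity gives an a priori bound on the sum of
all interactions. Antisymmetrizing over the Weyl group then allows a comparison
with free motion, which excludes spectrum on the walls of the chamber.

The corresponding classical limit, in which a triangulation spirals onto a
closed curve, is well known; see for example \cite{GMN}. The analysis follows
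the pattern of Kato's theory of smooth perturbations \cite{Kato} and its
application to repulsive potentials by Lavine \cite{La}. The cluster
structures that we use are due to Fock, Goncharov, Shen and Ip, and are
recalled in Section \ref{Teich}.

\section{Notation and conventions}

The simple roots $\al_i$, $i\in I$, span a Euclidean space $\fa$. We put
$d_i=\frac12(\al_i,\al_i)$, with $d_i=1$ for long roots, and call the elements
of $I$ colours. The Weyl group $W$ has simple reflections $\sigma_i$ and
longest element $w_0$. We write $\nu^*=-w_0\nu$ and $\al_{i^*}=\al_i^*$. The
letter $C$ denotes constants, and $\langle z\rangle=(1+z^2)^{1/2}$.

Starting from Faddeev's function
\[
\log e_b(z)=\frac14\int_{\BR+\ii0}\frac{dw}{w}\,
\frac{e^{-2\ii zw}}{\sinh(bw)\sinh(b^{-1}w)}\,,
\]
we define
\[
\Phi_i(z)=\frac1{e_{b\sqrt{d_i}}\big(z/\sqrt{d_i}\big)}\,,\qquad
\phi_i=\frac{\ii}{2\pi}\frac{\Phi_i'}{\Phi_i}\,,\qquad u_i=\min(1,\phi_i).
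\]
The colour will be omitted when it is that of the argument. On $\BR$ we have
$|\Phi|=1$, and $\Phi\to1$, $\phi\to0$, $\phi'\to0$ at $-\infty$. The integral
shows that $\phi''$ is a positive multiple of the convolution of two functions
of the form $\cosh^{-2}(cz)$. Hence $\phi=\max(z,0)*\phi''$ is positive,
increasing and log-concave, and $\phi'/\phi$ is bounded. It follows that for
some $c_1,c_2>0$,
\begin{equation}\label{bounds}
\begin{gathered}
\phi(z+1)\le C\phi(z),\qquad |\Phi(z)-1|\le Cu(z),\\
C^{-1}\min(1,e^{2c_2z})\le u(z)\le Ce^{2c_1z}.
\end{gathered}
\end{equation}

Let $V$ be a finite-dimensional real vector space with a skew form $\om$. A
\emph{Weyl system} over $V$ assigns self-adjoint operators $\SX(v)$ linearly to
$v\in V$, such that $[\SX(v),\SX(w)]=\om(v,w)/2\pi\ii$ holds in exponentiated
form. The irreducible systems are classified by their central characters, which
are linear functionals on the radical of $\om$. When one system is fixed we
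write $v$ for $\SX(v)$. The operators $\Phi(y)^{\pm1}$ preserve the space of
smooth vectors of the Heisenberg group, and on that space
\begin{equation}\label{kick}
\Phi(y)\,v\,\Phi(y)^{-1}=v+\om(v,y)\,\phi(y).
\end{equation}
If $\om(v,w)=d_i$ and $\SB=\Phi_i(w-v)$, the difference equation and the
pentagon identity \cite{FKV} read
\begin{equation}\label{pent}
\SB\,e^{2\pi bv}\,\SB^{-1}=e^{2\pi bv}+e^{2\pi bw},\qquad
\SB\,\Phi_i(v)\,\SB^{-1}=\Phi_i(v)\Phi_i(w).
\end{equation}
As usual, the first formula defines the sum as a self-adjoint operator.

An identity between products of operators $\Phi(v)^{\pm1}$ and $e^{2\pi\ii v}$
which holds in all Weyl systems over $V$ also holds in all systems over any
subspace $V_1$ containing its arguments. Indeed, inducing from $V_1$ to $V$ and
restricting back gives the direct integral of the shifted systems
$\SX(v)+\om(w,v)$, $w\in V/V_1$. Both sides of the identity are strongly
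continuous in $w$, so they agree at $w=0$.

\section{Quantum higher Teichm\"uller theory}\label{Teich}

We recall the construction of \cite{FG2,GS} in coordinates suited to our
purpose. Signs are as in \cite{I3,I4}. A surface $\BS$ is oriented, may have
punctures, and has at least one marked point on each boundary component.
Punctures and marked points are called vertices, and triangulations are ideal.

\subsection{Triangles and fans}

A triangle $T$ is \emph{dressed} by choosing a corner, the apex, and a reduced
word $(i_1,\dots,i_N)$ of $w_0$. The orientation distinguishes a first and a
last side at the apex. The third side is the base. The space $V_T$ has a basis
$a_s,k_i,\beta_i$, where $1\le s\le N$ and $i\in I$, with
\begin{equation}\label{form}
\begin{gathered}
\om(a_s,a_{s'})=\tfrac12(\al_{i_s},\al_{i_{s'}})\quad(s<s'),\qquad
\om(a_s,k_j)=\tfrac12(\al_{i_s},\al_j),\\
\om(k_i,k_j)=\om(\beta_i,k_j)=0 .
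\end{gathered}
\end{equation}
Moreover $\om(\beta_j,a_s)=d_j$ if
$\sigma_{i_1}\cdots\sigma_{i_{s-1}}\al_{i_s}=\al_j$, and it is zero otherwise.
The values $\om(\beta_i,\beta_j)$ will not be needed.

The \emph{cluster basis} is as follows. If the colour $i$ occurs at
$s_1<\dots<s_p$, it contains $a_{s_1}$ on the first side, the inner vectors
$a_{s_2}-a_{s_1},\dots,a_{s_p}-a_{s_{p-1}}$, and $k_i-a_{s_p}$ on the last
side. The $\beta_j$ lie on the base. The $r$ vectors on a side are labelled by
$I$ from either end, the two labels being exchanged by $i\mapsto i^*$. Seen
from the apex, the label is the colour.

For a dressed triangulation $\tau$, the space $V_\tau\subset\bigoplus_TV_T$ has
as its cluster basis the inner vectors, the sums of equally labelled vectors
along each internal edge, and the vectors on boundary edges. The last ones are
called frozen.

A \emph{fan} is a sequence of triangles with a common apex, the last side of
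each being glued to the first side of the next. Its word is the concatenation
of their words, and its $k_i$ is the sum of their $k_i$. Its $a_s$ is the
vector of the relevant triangle plus the vectors $k_{i_s}$ of all preceding
triangles. Then \eqref{form} holds for the fan, and $\om(\beta,a_s)\ge0$ for
all base vectors $\beta$. The \emph{potentials} of the fan are
\[
\SK_i=e^{2\pi bk_i},\qquad \SW_i=\sum_{s:\,i_s=i}e^{2\pi ba_s}.
\]
Repeated use of \eqref{pent} defines $\SW_i$ as a positive self-adjoint
operator, and shows that it is characterized by
\begin{equation}\label{qexp}
\Phi_i\Big(\frac{\log\SW_i}{2\pi b}+\ep\Big)=\prod_{s:\,i_s=i}\Phi_i(a_s+\ep),
\qquad\ep\in\BR .
\end{equation}
In all products the index increases from left to right.

\subsection{Changes of triangulation}

Mutation at a non-frozen basis vector $y$ of colour $i$ replaces $y$ by $-y$
and every other basis vector $e$ by $e+\max(0,\om(y,e)/d_i)\,y$. It also
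conjugates the Weyl system by $\Phi_i(y)$. A sequence of mutations from $\tau$
to $\tilde\tau$ therefore acts as
\begin{equation}\label{change}
\SX_{\tilde\tau}(v)=\SB\,\SX_\tau(Lv)\,\SB^{-1}.
\end{equation}
Here $\SB$ is a product of dilogarithms, evaluated in $\SX_\tau$, of vectors in
the span of the non-frozen basis vectors. The isomorphism
$L:V_{\tilde\tau}\to V_\tau$ preserves $\om$ and this span, and it fixes the
frozen vectors modulo the span. We use the following results of \cite{FG2,GS}.

\begin{itemize}
\item[(Q1)] The change of coordinates between two dressed triangulations of a
polygon is a sequence of mutations. The resulting map \eqref{change} does not
depend on the sequence chosen. Flips are given by the exchanges of letters in
a double word \cite{FG1}, recalled in Section \ref{exch}.
\item[(Q2)] Let $P$ be a corner of a polygon. Choose a dressed triangulation in
which all triangles at $P$ have their apex at $P$, so that they form a fan. The
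potentials $\SK_i^P,\SW_i^P$ of this fan do not depend on the choice, and the
maps $L$ preserve its vectors $k_i^P$.
\end{itemize}

Formula \eqref{change} is compatible with gluing sides of polygons. Flips and
changes of dressing thus act on Weyl systems for any surface. The relations
among flips are generated by those in a pentagon and by the commutation of
flips in quadrilaterals without a common triangle \cite{FST}. Hence the map
\eqref{change} depends only on $\tau$ and $\tilde\tau$ on every surface, with
self-folded triangles allowed.

A \emph{quantization} of $\BS$ is a family of Weyl systems $\SX_\tau$ on one
Hilbert space which are related by \eqref{change}. It is determined by any one
member. We write $\CH_\chi(\BS)$ for the irreducible quantization with central
character $\chi$. A mapping class $f$ preserving $\chi$ acts by the unitary,
unique up to a phase, which conjugates $\SX_\tau(v)$ into $\SX_{f\tau}(fv)$.

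By (Q2), every corner of a triangle has vectors $k_i$, whatever the dressing.
By \eqref{form}, their sum $k_i^P$ over all corners at a vertex $P$ is
orthogonal to all non-frozen basis vectors. For a puncture $O$ the sum lies in
the radical. We say that $O$ has \emph{weight} $\lambda\in\fa$ if
$\SX_\tau(k^O_i)=-(\al_i,\lambda)$.

\subsection{The positive representations}

Let $\BD_1$ be the disk with one puncture $O$ and two marked points $P_\pm$,
triangulated by two triangles $P_+P_-O$. The following is the cluster
realization of \cite{I3,GS}; see also \cite{I4}.

\begin{itemize}
\item[(Q3)] The space $V_\tau$ has dimension $2N+2r$, and its radical has the
basis $k_i^O$, $k_i^{P_+}+k_{i^*}^{P_-}$. Take the irreducible quantization in
which the vectors of the second kind act by zero and $O$ has weight $\lambda$.
Then
\[
\mathbf f_i=\SW_i^{P_+},\qquad \mathbf e_i=\SW_{i^*}^{P_-},\qquad
\mathbf K_i=\SK_{i^*}^{P_-}=(\SK_i^{P_+})^{-1}
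\]
are the rescaled Chevalley generators in the positive representation
$\CP_\lambda\simeq L^2(\BR^N)$, up to the normalization of the label $\lambda$.
\end{itemize}
The coproduct is
\[
\Delta(\mathbf e_i)=1\ot\mathbf e_i+\mathbf e_i\ot\mathbf K_i,\quad
\Delta(\mathbf f_i)=\mathbf f_i\ot1+\mathbf K_i^{-1}\ot\mathbf f_i,\quad
\Delta(\mathbf K_i)=\mathbf K_i\ot\mathbf K_i,
\]
with the sums understood as in \eqref{pent}. The dual generators of the modular
double are powers of these positive operators. They are therefore intertwined
by any unitary that intertwines $\mathbf e_i,\mathbf f_i,\mathbf K_i$.

\section{The Dehn twist}

\subsection{Exchanging two fans}\label{exch}

Glue two fans along their first sides, with the apexes at opposite ends. We use
primes for the second fan and replace its colours $i$ by $i^*$, so that glued
vectors have equal colours. Consider the list
\[
(-k_i')_{i\in I},\quad -a'_{\ell'},\dots,-a'_1,\quad a_1,\dots,a_\ell,\quad
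(k_i)_{i\in I}.
\]
Apart from the base vectors, the cluster basis consists of the differences of
consecutive entries of equal colour. The flips that move the two fans through
each other are performed by moving $-a_1'$, then $-a_2'$, and so on, to the
right of all the $a_s$. Passing an entry of another colour has no effect.
Passing an entry of the same colour is the mutation at the basis vector between
the two.

To compute the result, let $-a_t',a_s$ be adjacent and of colour $i$, and put
$y=a_s+a_t'$. By \eqref{form}, $y$ is orthogonal to these two entries. Its
pairing with any other entry, of colour $j$, is $\frac12(\al_i,\al_j)$ if that
entry lies to the right, and $-\frac12(\al_i,\al_j)$ if it lies to the left.
So $\om(y,e)=d_i$ for the two neighbouring basis vectors $e$ of colour $i$, and
$\om(y,e)\le0$ for all others. The mutated basis therefore consists again of
the base vectors and the consecutive differences, now in the new list.

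At the end the two fans have their old bases and are glued along their last
sides. The change \eqref{change} is given by the unitary
\begin{equation}\label{F}
\SF=\prod_{t=1}^{\ell'}\ \prod_{s:\,i_s=i_t'}\Phi(a_s+a_t')
\end{equation}
and by the linear map
\begin{equation}\label{L}
L:\quad a_s\mapsto a_s+k'_{i_s},\qquad a_t'\mapsto a_t'+k_{i_t'},
\end{equation}
which fixes $k_i$, $k_i'$ and the base vectors. The factors $(s,t)$ and
$(s',t')$ of $\SF$ commute if $s<s'$ and $t>t'$. In particular \eqref{F} is
symmetric in the two fans.

\subsection{Triangulations adapted to a curve}\label{adapted}

Let $\gamma$ be a simple closed curve in $\BS$ which does not bound a disk with
at most one puncture. We assume throughout that \emph{each component of
$\BS\setminus\gamma$ contains a vertex}. Let $\BS'$ be obtained by cutting along
$\gamma$ and shrinking the two new circles to punctures $O$ and $O'$.

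Call a dressed triangulation $\tau'$ of $\BS'$ \emph{admissible} if no edge has
both ends in $\{O,O'\}$, and the triangles at $O$ and $O'$ have their apexes
there. Such triangulations exist: join $O$ and $O'$ to old vertices by disjoint
arcs, enclose these in self-folded triangles, and triangulate the rest.

Choose edges $E$ at $O$ and $E'$ at $O'$. Cutting along them turns the
triangles at $O$ and $O'$ into two fans, with $m$ and $m'$ triangles. Reglue
these first side to first side and last side to last side, with opposite
apexes. The fans now form an annulus with core $\gamma$. We obtain a dressed
triangulation $\tau_0$ of $\BS$, unique up to Dehn twists along $\gamma$.
Exchanging the fans gives the image $\tau_1$ of $\tau_0$ under a Dehn twist,
and iterating gives $\tau_n$. We identify all $V_{\tau_n}$ with $V=V_{\tau_0}$
by the twist, and fix a Weyl system $\SX_{\tau_0}$ on a Hilbert space $\CH$.

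Write \eqref{F} as $\SF=\Phi(y_1)\cdots\Phi(y_M)$, and let $c(l)$ be the colour
of $y_l$. Every colour occurs. The vectors $\nu_i=-(k_i+k_i')$ belong to $V$,
and
\begin{equation}\label{nu}
\om(\nu_i,\nu_j)=0,\qquad\om(\nu_j,y_l)=(\al_j,\al_{c(l)}).
\end{equation}
The subspace $V^0\subset V$ orthogonal to all $\nu_i$ thus has codimension $r$.
It is spanned by the $\nu_i$ and the basis vectors not on the two reglued
edges.

The map \eqref{L} fixes $V^0$ and sends $y_l$ to $y_l-\nu_{c(l)}$. Let $\nu$ be
the $\fa$-valued operator with $(\al_i,\nu)=\nu_i$. Then $L$ is implemented by
$\SG=e^{-\pi\ii(\nu,\nu)}$, and the Dehn twist by $\SD=\SF\SG$. Putting
$y_{l+M}=y_l-\nu_{c(l)}$ and $c(l+M)=c(l)$, we find
\begin{equation}\label{U}
\begin{gathered}
\SU_n:=\SD^n\SG^{-n}=\Phi(y_1)\Phi(y_2)\cdots\Phi(y_{nM}),\\
\SX_{\tau_n}(v)=\SU_n\,v\,\SU_n^{-1}\qquad(v\in V^0).
\end{gathered}
\end{equation}

We will also need to change the edge $E$. If $m\ge2$, factor $\SF=\SA\SA'$,
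where $\SA$ contains the factors with $s\le N$. Then $\SA$ exchanges only the
first triangle of the first fan with the second fan. This produces the
triangulation $\tilde\tau_0$ belonging to the next edge $\tilde E$ at $O$, in
which that triangle comes last. By \eqref{L}, the product \eqref{F} for
$\tilde\tau_0$ corresponds to $\SA'\cdot\SG\SA\SG^{-1}$. So the infinite product
for $\tilde\tau_0$ is the one for $\tau_0$, with $\SA$ removed and commuting
factors reordered.

\subsection{An a priori bound}

For $\psi\in\CH$ put $\psi_0=\psi$ and $\psi_l=\Phi(y_l)^{-1}\psi_{l-1}$, so
that $\psi_{nM}=\SU_n^{-1}\psi$.

\begin{propn}\label{apriori}
For a dense set of smooth vectors $\psi$,
\begin{equation}\label{K}
\sum_{l\ge1}\big\langle\psi_{l-1},\phi(y_l)\,\psi_{l-1}\big\rangle<\infty .
\end{equation}
If $m\ge2$ or $m'\ge2$, this holds for all smooth vectors.
\end{propn}

\begin{proof}
By symmetry we may assume $m\ge2$. The case $m=m'=1$, which is not needed for
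Theorem \ref{CG}, is treated in Appendix \ref{app}.

It suffices to bound the terms of \eqref{K} which involve one fixed letter
$a_{s_0}$. Reordering commuting factors does not change the terms. By the last
paragraph of Section \ref{adapted}, we may therefore assume $s_0>N$.

We first describe the effect of a braid move on a segment of the word. Let $Z$
be the span of the differences of equally coloured $a_s$ in the segment. Apply
(Q1), (Q2) and \eqref{qexp} to a triangle for the rank two root system of the
move. We obtain a product $\SB$ of dilogarithms of vectors in $Z$, and vectors
$\tilde a_s$ satisfying \eqref{form} for the new word, such that
\[
\prod_{s:\,i_s=j}\Phi_j(a_s)=\SB\prod_{s:\,\tilde\imath_s=j}\Phi_j(\tilde a_s)\,\SB^{-1}
\]
for each $j$, the products running over the segment. Each $\tilde a_s$ agrees
modulo $Z$ with an old vector of the same colour in the segment. The space $Z$
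is orthogonal to all other $a_s$, and to all $a_t'$, $k_i$, $k_i'$. Hence $\SB$
commutes with $\SG$, and it conjugates the product \eqref{F} for the new word
into the product for the old one.

The word $(i_1,\dots,i_{s_0-1})$ begins with a reduced word of $w_0$. In the
positive braid monoid we have $w_0\sigma_j=\sigma_{j^*}w_0$, and $w_0$ has a
reduced word ending in any given letter. So braid moves on this initial segment
can make it end in $i_{s_0}$. Let $\SB_0$ be the corresponding unitary, and put
$\rho=a_{s_0}-\tilde a_{s_0-1}$. This vector is orthogonal to all the remaining
letters and to all $k_i,k_i'$.

Now replace the operator $a_{s_0}$ by $a_{s_0}+\ep$ in \eqref{U}, where
$\ep\in\BR$, and call the result $\SU_n(\ep)$. The pentagon identity gives
\[
\Phi(\tilde a_{s_0-1}+a_t')\,\Phi(a_{s_0}+\ep+a_t')
=\Phi(\rho+\ep)\,\Phi(\tilde a_{s_0-1}+a_t')\,\Phi(\rho+\ep)^{-1}.
\]
Since $\Phi(\rho+\ep)$ commutes with $\SG$ and with all the other factors,
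\[
\SU_n(\ep)=\SB_0\Phi(\rho+\ep)\,\tilde\SU_n\,\Phi(\rho+\ep)^{-1}\SB_0^{-1}.
\]
Here $\tilde\SU_n$ is the product for the new word with the letter $s_0$
deleted, and it does not depend on $\ep$. We compute
$\frac{\ii}{2\pi}\langle\psi,\SU_n'(0)\SU_n^{-1}\psi\rangle$ from both sides,
for smooth $\psi$. With $\SR=\SB_0\phi(\rho)\SB_0^{-1}\ge0$, the result is
\[
\sum_{\substack{l\le nM\\ y_l\text{ involves }a_{s_0}}}
\langle\psi_{l-1},\phi(y_l)\psi_{l-1}\rangle
=\langle\psi,\SR\psi\rangle-\langle\psi_{nM},\SR\psi_{nM}\rangle
\le\langle\psi,\SR\psi\rangle .\qedhere
\]
\end{proof}

\section{The wave operator}

Let $\CH_+\subset\CH$ be the spectral subspace on which $\nu\in C_+$.

\begin{thm}\label{wave}
The strong limit $\SC=\lim_{n\to\infty}\SU_n^{-1}$ exists and is a unitary
operator from $\CH$ onto $\CH_+$. It satisfies $\SC\SD=\SG\SC$. On $\CH_+$ we
have $\SU_n\to\SC^{-1}$ and $\Phi(y_l)\to1$ strongly.
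\end{thm}

The proof uses only \eqref{nu}, \eqref{U} and Proposition \ref{apriori}.

\subsection{Existence on $\CH_+$}\label{cook}

Let $\eta$ be a smooth vector on whose spectral support all $\nu_i\ge2\ep$, for
some $\ep>0$. Such vectors are dense in $\CH_+$. Let $y=y_l$ with $l\le M$, and
put $i=c(l)$ and $\kappa=\pi/2d_i$. By \eqref{nu},
\[
y-n\nu_i=-n\,e^{\ii\kappa y^2/n}\,\nu_i\,e^{-\ii\kappa y^2/n}.
\]
As $y$ is a differential operator in $\nu_i$, both $\eta$ and $y^2\eta$ are
annihilated by the spectral projection $1_{\{\nu_i\le\ep\}}$. Taylor's formula
gives
\[
\big\|1_{\{y-n\nu_i\ge-\ep n\}}\eta\big\|
=\big\|1_{\{\nu_i\le\ep\}}e^{-\ii\kappa y^2/n}\eta\big\|\le Cn^{-2}.
\]
Together with \eqref{bounds}, this shows that
$\sum_l\|(\Phi(y_l)-1)\eta\|<\infty$. Hence on $\CH_+$ the operators
$\Phi(y_l)$ converge strongly to $1$, and $\SU_n$ converges strongly to an
isometry $\Omega$. In particular $\SU_n^{-1}\Omega\eta\to\eta$.

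It remains to prove completeness: for $\psi$ as in Proposition \ref{apriori},
the vectors $\psi_{nM}$ converge to an element of $\CH_+$. By density the same
then holds for all $\psi$, and the other assertions of the theorem follow.

\subsection{Position variables and a cutoff}

Choose one $y_l$ of each colour. By \eqref{nu}, we can add linear combinations
of the $\nu_j$ to them to obtain mutually orthogonal vectors $x_i$. Then
$y_l-x_{c(l)}\in V^0$ for all $l$. The Stone--von Neumann theorem gives
\begin{equation}\label{SvN}
\CH=L^2(\fa)\ot\CK,\qquad x_i=(\al_i,x),\qquad \nu=\frac1{2\pi\ii}\nabla .
\end{equation}
Thus $\SG^t$ is a free Schr\"odinger evolution. We put
$x(t)=\SG^tx\,\SG^{-t}=x-t\nu$.

For a centred Gaussian probability density $\varrho$ on $V^0$, define
\[
\sg=\int_{V^0}dv\ \varrho(v)\,e^{2\pi\ii v}.
\]
This is a self-adjoint contraction which commutes with $\nu$.

\begin{lem}\label{tight}
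If $\psi$ satisfies \eqref{K}, then $\sup_l\|(1-\sg)\psi_l\|\to0$ as the
variance of $\varrho$ tends to zero.
\end{lem}

\begin{proof}
Let $v\in V^0$ with $|v|\le1$, and put $y=y_l$ and $p=\om(v,y)$. Since $p$ is
periodic in $l$, we have $|p|\le C|v|$. Furthermore
\[
\Phi(y)e^{2\pi\ii v}\Phi(y)^{-1}-e^{2\pi\ii v}
=e^{\pi\ii v}\Big(\frac{\Phi(y-p/2)}{\Phi(y+p/2)}-1\Big)e^{\pi\ii v},
\]
and the bracket has modulus at most $2\pi|p|\,\phi(y+|p|/2)$. The
Cauchy--Schwarz inequality and \eqref{bounds} give
\[
\big|\langle\psi_l,e^{2\pi\ii v}\psi_l\rangle
-\langle\psi_{l-1},e^{2\pi\ii v}\psi_{l-1}\rangle\big|
\le C|v|\,\langle\psi_{l-1},\phi(y_l)\psi_{l-1}\rangle .
\]
Summing over $l$ shows that $\|(1-e^{2\pi\ii v})\psi_l\|\to0$ as $v\to0$,
uniformly in $l$. Now average over $v$.
\end{proof}

\begin{lem}\label{weights}
Fix $\varrho$, and let $\sg'$ be $\sg$ or one of the $\nu_j\sg$. For
$nM<l\le(n+1)M$, $i=c(l)$, $t\in[n,n+1]$ and $\zeta\in\CH$,
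\begin{align}
\big\|1_{\{x_i(t)\ge-1\}}\,\sg'\zeta\big\|&\le C\big\|u(y_l)^{1/2}\zeta\big\|,
\label{w1}\\
\big\|u(y_l)^{1/2}\,\sg\,1_{\{x_i(t)\le0\}}\zeta\big\|
&\le C\big\|\langle x_i(t)\rangle^{-2}\zeta\big\|,\label{w2}
\end{align}
with $C$ independent of $n$, $l$ and $t$.
\end{lem}

\begin{proof}
Conjugating by $\SG^n$, we may take $n=0$. The operator $\sg'$ is the integral
of $e^{2\pi\ii v}$ against $\varrho$ or a derivative of $\varrho$. Let
$w,w'\in V$ with $w-w'\in V^0$. For real $z$, the operator
$e^{\ii zw}\sg'e^{-\ii zw'}$ is an integral of the same kind. Its density is
translated by $z(w-w')/2\pi$ and multiplied by the exponential of a quadratic
polynomial in $(z,v)$ which is affine in $v$. This density is an entire
$L^1$-valued function of $z$. Continuing to imaginary $z$ gives, for real
$\theta$,
\begin{equation}\label{expw}
\|e^{\theta w}\sg'\zeta\|\le C\|e^{\theta w'}\zeta\|,
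\end{equation}
with $C$ locally uniform in $w$ and $w'$.

For \eqref{w1}, split $\zeta$ according to the sign of $y_l$. On the part with
$y_l\ge0$, use that $\sg'$ is bounded and $u$ is bounded below. On the other
part, use \eqref{expw} with $w=x_i(t)$, $w'=y_l$, $\theta=c_2$, together with
\eqref{bounds}.

For \eqref{w2}, use $u^{1/2}\le Ce^{c_1z}$, then \eqref{expw} with $w=y_l$,
$w'=x_i(t)$, $\theta=c_1$. Finally, $e^{c_1z}\le C\langle z\rangle^{-2}$ for
$z\le0$.
\end{proof}

\subsection{Reflection in the walls}

The Weyl group acts on the factor $L^2(\fa)$ in \eqref{SvN} and commutes with
$\SG^t$. Let $\mathsf S=\sum_{w\in W}\det(w)\,w$. This is $|W|$ times the
orthogonal projection onto the antisymmetric vectors.

\begin{lem}\label{odd}
For antisymmetric $\eta$, all $i\in I$ and all $t\in\BR$,
\[
\sum_{n\in\mathbb Z}\big\|\langle x_i(n+t)\rangle^{-2}\eta\big\|^2\le C\|\eta\|^2 .
\]
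\end{lem}

\begin{proof}
Replacing $\eta$ by $\SG^{-t}\eta$, we may take $t=0$. The evolution in the
directions orthogonal to $\al_i$ commutes with $x_i$. We are therefore reduced
to odd functions of one variable $z$, with values in a Hilbert space.

On odd functions the kernel of $\SG^n$, $n\ne0$, has modulus
\[
|n|^{-1/2}\,|\sin(2\pi zz'/n)|\le2\pi|n|^{-3/2}|zz'|.
\]
Since $z\langle z\rangle^{-2}$ is square integrable, the operator
$\langle x_i\rangle^{-2}\SG^n\langle x_i\rangle^{-2}$ has norm at most
$C\langle n\rangle^{-3/2}$ on odd functions. Consider the map
$J:\eta\mapsto(\langle x_i\rangle^{-2}\SG^{-n}\eta)_n$. The bound is summable
in $n$, so Schur's test shows that $JJ^*$, and hence $J$, is bounded.
\end{proof}

\subsection{Completeness}

Let $\psi$ satisfy \eqref{K}, and fix $\varrho$. The numbers
\[
\delta_n=\sum_{nM<l\le(n+1)M}\big\|u(y_l)^{1/2}\psi_{l-1}\big\|
\]
are square summable. For $l$ in the range of this sum, \eqref{bounds} gives
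$\|\psi_{l-1}-\psi_{nM}\|\le C\delta_n$. As $u\le1$, it follows that
$\|u(y_l)^{1/2}\psi_{nM}\|\le C\delta_n$. Every colour occurs in this range, so
\eqref{w1} yields
\begin{equation}\label{near}
\big\|1_{\{x_i(t)\ge-1\}}\,\sg'\psi_{nM}\big\|\le C\delta_n\qquad
(i\in I,\ n\le t\le n+1).
\end{equation}

Let $h_0$ be a smooth function with values in $[0,1]$, equal to $1$ on
$(-\infty,-1]$ and to $0$ on $[0,\infty)$. Put
\[
\mathsf h(t)=\prod_{i\in I}h_0(x_i(t)),\qquad \xi_n=\mathsf h(n)\,\sg\,\psi_{nM}.
\]
Then $\xi_n-\sg\psi_{nM}\to0$ by \eqref{near}. Moreover
\[
\xi_{n+1}-\xi_n=\int_n^{n+1}\!dt\ \dot{\mathsf h}(t)\,\sg\,\psi_{nM}
+\sum_{nM<l\le(n+1)M}\mathsf h(n+1)\,\sg\,\big(\Phi(y_l)^{-1}-1\big)\psi_{l-1}.
\]
We pair this with an antisymmetric vector $\eta$.

The derivative $\dot{\mathsf h}(t)$ is a finite sum of terms $H(x(t))$ and
$H(x(t))\nu_j$. Each $H$ is bounded and supported in a slab $-1\le x_i\le0$.
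By \eqref{near}, the integral contributes at most
\[
C\delta_n\sum_i\int_n^{n+1}dt\ \|\langle x_i(t)\rangle^{-2}\eta\|.
\]
In the sum we use $|\Phi^{-1}-1|\le Cu^{1/2}\cdot u^{1/2}$ and move one factor
to the side of $\eta$. By \eqref{w2}, the sum contributes at most
\[
C\delta_n\sum_i\|\langle x_i(n+1)\rangle^{-2}\eta\|.
\]
Now sum over $n$, apply the Cauchy--Schwarz inequality and Lemma \ref{odd}, and
take the supremum over unit vectors $\eta$. This gives
\[
\|\mathsf S(\xi_{n'}-\xi_n)\|\le C\Big(\sum_{p\ge n}\delta_p^2\Big)^{1/2}
\qquad(n'>n).
\]
So $\mathsf S\xi_n$ converges to a vector $\xi$.

Let $\Pi_n$ be the spectral projection on which $x_i(n)<0$ for all $i$. Then
$\Pi_n\xi_n=\xi_n$. Also $\Pi_n\mathsf S\Pi_n=\Pi_n$, because distinct Weyl
chambers are disjoint. Therefore
\[
\xi_n=\Pi_n\mathsf S\xi_n=\Pi_n\xi+o(1).
\]
The unitary groups of $x(n)/n$ converge strongly to those of $-\nu$, and the
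spectral measure of $\nu$ does not charge the walls. Hence $\Pi_n$ converges
strongly to the projection onto $\CH_+$.

We conclude that $\sg\psi_{nM}$ converges to an element of $\CH_+$. By Lemma
\ref{tight}, so does $\psi_{nM}$. This proves Theorem \ref{wave}. \qed

\section{The cutting operation}

We keep the assumptions of Section \ref{adapted}. Both $V_{\tau'}$ and $V$ are
subspaces of $\bigoplus_TV_T$. Define $\iota:V_{\tau'}\to V$ on the cluster
basis by
\[
\iota(e)=\begin{cases}
e+k_i'&\text{if $e$ has colour $i$ and lies on $E$,}\\
e+k_i&\text{if $e$ has colour $i$ and lies on $E'$,}\\
e&\text{otherwise.}\end{cases}
\]
Then $\iota(k_i)=\iota(k_i')=-\nu_i$, and the image of $\iota$ is $V^0$. The
map preserves $\om$, since $k_i$ and $k_i'$ lie in the radical of $V_{\tau'}$.

The radical of $V^0$ is the direct sum of the radical of $V$ and the span of
the $\nu_i$. A central character $\chi$ of $\BS$ and a point $\nu\in\fa$
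therefore determine, through $\iota$, an irreducible quantization
$\CH_{\chi,\nu}(\BS')$. In it, $O$ and $O'$ have weights $\nu$ and $\nu^*$.

\begin{thm}\label{cut}
For every $\fg$, every $b>0$ and every central character $\chi$, there is a
unitary operator
\[
\SC:\ \CH_\chi(\BS)\ \longrightarrow\ \int_{C_+}^\oplus d\nu\ \CH_{\chi,\nu}(\BS')
\]
with the following properties.
\begin{enumerate}
\item For every admissible $\tau'$, every choice of $E,E'$ and all
$v\in V_{\tau'}$,
\begin{equation}\label{limit}
\SC^{-1}e^{\ii\SX_{\tau'}(v)}\,\SC=\lim_{n\to\infty}e^{\ii\SX_{\tau_n}(\iota v)}
\end{equation}
strongly. This determines $\SC$ up to a phase depending on $\nu$.
\item A mapping class which preserves $\chi$, $\gamma$ and the two sides of
$\gamma$ acts fibrewise. Up to a phase depending on $\nu$, it acts as the
induced mapping class of $\BS'$.
\item The Dehn twist $\SD$ acts as multiplication by $e^{-\pi\ii(\nu,\nu)}$.
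\end{enumerate}
\end{thm}

\begin{proof}
Fix $\tau'$, $E$ and $E'$. The operators $e^{\ii v}$, $v\in V^0$, preserve
$\CH_+$. By \eqref{U} and Theorem \ref{wave}, the right side of \eqref{limit}
exists and equals $\SC^{-1}e^{\ii\,\iota v}\SC$. It defines a Weyl system
$\SX^\infty_{\tau'}$ over $V_{\tau'}$ on $\CH$.

Let $V_1\subset V$ be the orthogonal complement of the $x_i$ and $\nu_i$. It
acts irreducibly on the factor $\CK$ in \eqref{SvN}, and $V^0$ is the direct
sum of $V_1$ and the span of the $\nu_i$. After a Fourier transformation,
$\CH_+$ is therefore $\int_{C_+}^\oplus d\nu\,\CH_{\chi,\nu}(\BS')$. This proves
(3), and (1) for the chosen data. Uniqueness follows from Schur's lemma. We
must show that the systems $\SX_{\tau'}^\infty$ do not depend on $E,E'$, and
that they all belong to one quantization of $\BS'$.

\smallskip\noindent\emph{Independence of $E$ and $E'$.}
By symmetry it suffices to pass from $E$ to the next edge $\tilde E$. Let
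$\tilde\iota$ be the corresponding map, and let $\SA$ and $L$ describe the
change from $\tau_0$ to $\tilde\tau_0$, as in Section \ref{adapted}. By
\eqref{L}, the map $L$ fixes $k_i$, $k_i'$ and the basis vectors of $V_{\tau'}$
not on $E,\tilde E,E'$. It adds $k_i'$ to the vector of colour $i$ on $E$. These
vectors span $V_{\tau'}$, so $L\tilde\iota=\iota$. Thus
\[
\SX_{\tilde\tau_n}(\tilde\iota v)=\SU_n\SA_n\,\iota v\,\SA_n^{-1}\SU_n^{-1},
\qquad\SA_n=\SG^n\SA\SG^{-n}.
\]
By Theorem \ref{wave}, $\SA_n^{\pm1}\to1$ strongly on $\CH_+$. The two limits
therefore agree.

\smallskip\noindent\emph{Local changes.}
Suppose that two admissible triangulations $\tau'$ and $\tilde\tau'$ differ
only inside a triangle or a quadrilateral $Q$. At most one corner of $Q$ lies
in $\{O,O'\}$. We may thus choose $E$ and $E'$ common to both triangulations and
not interior to $Q$. For every $n$, the triangulations $\tau_n$ and
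$\tilde\tau_n$ then differ by the same change inside $Q$.

Consider \eqref{change} for this change. The arguments of the dilogarithms in
$\SB$ are fixed by $\iota$. The map $L$ preserves the coefficients of the basis
vectors on $E$ and $E'$, and by (Q2) it preserves $k_i$ and $k_i'$. So $L$
commutes with the maps $\iota$. Each factor of $\SB$, evaluated in
$\SX_{\tau_n}$, converges strongly as $n\to\infty$. Hence
$\SX^\infty_{\tau'}$ and $\SX^\infty_{\tilde\tau'}$ are related by
\eqref{change}.

\smallskip\noindent\emph{Connectedness.}
We use Mosher's combing lemma \cite{Mo}: if one keeps flipping the first edge
crossed by an oriented arc, one reaches after finitely many steps a
triangulation containing that arc. Each new edge ends at the initial vertex of
the arc, and edges disjoint from the arc are never flipped.

Apply this successively to the edges of a second admissible triangulation, each
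oriented so as to start outside $\{O,O'\}$. All intermediate triangulations are
then admissible, when suitably dressed. So any two admissible triangulations
are joined by local changes, and (1) follows.

\smallskip
Finally, let $f$ be a mapping class as in (2). It takes the sequence $\tau_n$
belonging to $\tau'$ to a sequence belonging to $f\tau'$. By (1), its operator
conjugates $\SX^\infty_{\tau'}(v)$ into $\SX^\infty_{f\tau'}(fv)$. In
particular it commutes with the weight of $O$, and so acts fibrewise. As the
fibres are irreducible, this proves (2).
\end{proof}

\section{The Clebsch--Gordan maps}

We now prove Theorem \ref{CG}. Glue two copies of $\BD_1$ along a boundary edge.
The result is a disk $\BD_2$ with two punctures and marked points $P_\pm$. Its
space $V_\tau$ is a subspace of codimension $r$ in the sum of the spaces for
the two copies, and it therefore acts on $\CP_\lambda\ot\CP_\mu$.

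This action is irreducible. Indeed, the central vector
$k_i^{P_+}+k_{i^*}^{P_-}$ of the first copy contains exactly one basis vector of
the glued edge, with coefficient $2$. These $r$ central vectors thus span a
complement of $V_\tau$. Hence $\CP_\lambda\ot\CP_\mu=\CH_\chi(\BD_2)$ for some
$\chi$.

The fans at $P_\pm$ in $\BD_2$ are the concatenations of those in the two
copies, in opposite orders at the two points. By \eqref{qexp}, their potentials
are $\Delta(\mathbf f_i)$, $\Delta(\mathbf e_i)$ and
$\Delta(\mathbf K_i)^{\pm1}$.

Let $\gamma$ surround both punctures. Then $\BS'$ is the disjoint union of
$\BD_1\ni O$ and a three-punctured sphere containing $O'$. Triangulate the
sphere by two triangles with three distinct vertices each, so that $m'=2$
throughout. Theorem \ref{cut} gives a unitary $\SC$ onto a direct integral over
$C_+$. Each fibre is the tensor product of an irreducible quantization of
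$\BD_1$, in which $O$ has weight $\nu$, and an irreducible quantization
$\CM^\nu_{\lambda\mu}$ of the sphere.

To identify the generators, let $T$ be the triangle with apex $P_+$ whose other
two corners are at $P_-$, and whose sides at $P_+$ are the two boundary edges.
By (Q2), the potentials at $P_+$ are the potentials of $T$, both in $\BD_1$ and
in $\BD_2$. They may be computed in any triangulation containing $T$, because
changes outside $T$ do not affect its operators $a_s,k_i$.

In $\BD_1$, the triangle $T$ and a self-folded triangle around $O$ form an
admissible triangulation. The associated triangulations $\tau_n$ of $\BD_2$ all
contain $T$, and $\iota$ fixes its vectors $a_s,k_i$. For these vectors the
sequence in \eqref{limit} is constant. So $\SC$ carries the potentials of
$\BD_2$ at $P_+$ to those of $\BD_1$. The same argument applies at $P_-$, with
the same $\SC$ by Theorem \ref{cut}(1). The two triangulations of $\BD_1$ used
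here differ by two admissible flips, which leave $m'=2$.

In particular the relation $\SK_i^{P_+}\SK_{i^*}^{P_-}=1$ holds in the fibres.
By (Q3) the first tensor factor is $\CP_\nu$, and $\SC$ intertwines the
generators as claimed. Finally, $\CP_\lambda\ot\CP_\mu$ has $2N$ degrees of
freedom, each fibre has $2N-r$, and $\CP_\nu$ has $N$. Therefore
$\CM^\nu_{\lambda\mu}\simeq L^2(\BR^{N-r})$. \qed

\medskip
For $\fg=\mathfrak{sl}_2$ the multiplicity space is one-dimensional, and we
recover the decomposition of \cite{PT,NT}. The density of the measure used
there amounts to a normalization of $\SC$.

\appendix
\section{Proof of Proposition \ref{apriori} for $m=m'=1$}\label{app}

Let $V_A\subset V$ be spanned by the inner vectors of the two triangles and the
vectors on the two reglued edges. It contains all $y_l$ and $\nu_i$. Call a
Weyl system over $V_A$ \emph{good} if \eqref{K} holds for a dense set of smooth
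vectors. It suffices to show that every system is good. (The resulting vectors
need only be smooth for $V_A$; nothing more is used in Lemma \ref{tight} or in
the proof of completeness, and this is how the proposition is meant here.)

By \eqref{kick} and \eqref{nu}, for smooth $\psi$,
\[
\langle\psi,\SX_{\tau_n}(\nu_j)\psi\rangle-\langle\psi,\nu_j\psi\rangle
=\sum_{l\le nM}(\al_j,\al_{c(l)})\,\langle\psi_{l-1},\phi(y_l)\psi_{l-1}\rangle .
\]
The matrix $(\al_j,\al_i)$ is invertible, so \eqref{K} is equivalent to the
boundedness of the left sides for all $j$. By (Q2), the operators
$\SX_{\tau_n}(\nu_j)$ are unaffected by a change of reduced words or a flip of a
base. The same is therefore true of \eqref{K}.

\subsection{Almost every shift is good}

Regard the two triangles as an annulus by itself, and attach a new triangle to
the base of the first. Let $\hat V\supset V_A$ be the space of the enlarged
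annulus. Flipping that base gives $m=2$. Hence \eqref{K} holds for all smooth
vectors of every Weyl system over $\hat V$.

Induce the given system from $V_A$ to $\hat V$. The restriction to $V_A$ is the
direct integral of the systems $\SX(v)+\om(w,v)$, $w\in\hat V/V_A$. Applying
Fubini's theorem to a countable dense set of smooth vectors, we see that almost
all of these systems are good.

On $V_A$, each functional $\om(w,\cdot)$ is a combination of the
$\om(\beta_j,\cdot)$, the $\om(\beta_j',\cdot)$, and a functional
$\om(w',\cdot)$ with $w'\in V_A$. A shift of the last kind is a unitary
equivalence. By symmetry, it remains to show that goodness is invariant under
shifts by multiples of $\om(\beta_j,\cdot)$.

\subsection{Invariance under shifts}

Suppose first that $j=j^*$. Let $P$ be the vertex of the annulus at both ends
of the first base. The sum $k_j^P$ over its three corners lies in
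$\beta_j+\beta_{j^*}+V_A=2\beta_j+V_A$, and it is orthogonal to $V_A$. So the
shift is a unitary equivalence.

Suppose now that $j\ne j^*$. A change of word alters $\beta_j$ by an element of
$V_A$, and hence alters the shift only by a unitary equivalence. Since
$\sigma_jw_0\sigma_j=\sigma_j\sigma_{j^*}w_0$ has length $N-2$, we may choose a
word which begins and ends with $j$. The shift then replaces $a_1$ by $a_1+\ep$
and fixes the other letters and $\nu$.

Write $\SF=\SA\SA'$, where $\SA$ now contains the factors with $s=1$. Removing
the initial factor $\SA$ from the infinite product does not affect goodness. It
replaces $\SF$ by $\SA'\cdot\SG\SA\SG^{-1}$. For $s\ge2$ and $t'>t$, the vectors
$a_1-\nu_j+a_t'$ and $a_s+a_{t'}'$ are orthogonal. We can therefore reorder
this product so that each factor $\Phi(a_1+\ep-\nu_j+a_t')$ directly follows
$\Phi(a_N+a_t')$.

Put $\rho=a_1-\nu_j-a_N\in V^0$. By \eqref{form} and \eqref{nu},
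\[
\om(a_N+a_t',\rho)=d_j,\qquad \om(a_s+a_t',\rho)=0\quad(1<s<N).
\]
The pentagon identity gives
\[
\SA'\cdot\SG\SA\SG^{-1}=\Phi(\rho+\ep)\,\SA'\,\Phi(\rho+\ep)^{-1},
\]
where $\SA'$ does not depend on $\ep$. The unitary $\Phi(\rho+\ep)$ commutes
with $\nu$ and preserves smooth vectors. By the criterion at the beginning of
this appendix, goodness does not depend on $\ep$. \qed

\end{document}
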